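\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\M}{\mathsf{M}}

\begin{document}
\title{Gibbsian characterizations for Bessel fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sections of a Bessel field are Gibbsian line ensembles. We characterize them through their Gibbs properties and the growth of a single curve. A squared Bessel Gibbsian line ensemble whose lowest curve is $o(|t|)$ in probability is the Bessel line ensemble, up to an independent dilation. Neither stationarity nor any control of the higher curves is assumed, and $o(|t|)$ cannot be replaced by $O(|t|)$. More generally, we classify the ensembles that satisfy the growth condition at one end only. The extreme ones are determinantal, and are indexed by a dilation or by a Laguerre--P\'olya function. We also classify all exponential Gibbsian line ensembles, with no growth assumption.
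\end{abstract}
\maketitle

\section{Introduction and main results}

Edge limits of non-intersecting paths inherit a local resampling rule, called a Gibbs property. At the soft edge, Corwin and Hammond \cite{CH} established the Brownian Gibbs property of the Airy line ensemble, and conjectured that this property and stationarity essentially determine it. Aggarwal and Huang \cite{AH} proved a stronger statement: it is enough that the top curve is asymptotic to a parabola. A theorem of this kind identifies a scaling limit without any formula for the prelimit.

At the hard edge, the corresponding objects are the sections of a \emph{Bessel field} $\cB(\alpha,t)$, the limit of the smallest squared singular values of nested complex Brownian matrices. For fixed $\alpha$ one obtains the \emph{Bessel line ensemble} $\cB^\alpha$ of Wu \cite{Wu}, which has the squared Bessel Gibbs property. For fixed $t$, Benigni, Hung and Wu \cite{BHW} proved an exponential Gibbs property. To our knowledge, no converse was known in either case, even for stationary ensembles. In this paper we prove sharp converses to both results, and we determine the other ensembles that appear when the growth conditions are relaxed.

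\subsection{Two Gibbs properties}
Fix $\alpha\ge0$ and put
\begin{equation}\label{def:p}
g(z)=z^{-\alpha/2}J_\alpha(2\sqrt z)=\sum_{k\ge0}\frac{(-z)^k}{k!\,\Gamma(\alpha+k+1)},\qquad
p_t(x,y)=\frac{y^\alpha}{t^{\alpha+1}}e^{-(x+y)/t}g\Big(-\frac{xy}{t^2}\Big).
\end{equation}
Then $p_t$ is the transition density of the squared Bessel process with generator $x\partial_x^2+(\alpha+1)\partial_x$. This is the time normalization of \cite{BHW}; that of \cite{Wu} differs by a factor $2$. Let $\W^k=\{0<x_1<\dots<x_k\}$. Take $\vec x,\vec y\in\W^k$ and a continuous $f:[s,t]\to(0,\infty]$ with $f(s)>x_k$ and $f(t)>y_k$. We write $\bP^{s,t,\vec x,\vec y,f}$ for the law of $k$ independent squared Bessel bridges from $\vec x$ to $\vec y$ on $[s,t]$, conditioned not to meet and to stay below $f$.

\begin{definition}
A squared Bessel Gibbsian line ensemble is a random sequence of continuous curves $0<X_1<X_2<\cdots$ on $\R$ with the following property. For all $k$ and $s<t$, the law of $X_{\le k}=(X_1,\dots,X_k)$ on $(s,t)$, given everything else, is $\bP^{s,t,X_{\le k}(s),X_{\le k}(t),X_{k+1}}$.
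\end{definition}

\begin{definition}\label{def:exp}
An exponential Gibbsian line ensemble is a random array $Y_k(\alpha)$, $k\in\mathbb N$, $\alpha\in\mathbb N_0$, with
\begin{equation}\label{interlace}
0<Y_k(\alpha)<Y_k(\alpha+1)<Y_{k+1}(\alpha),
\end{equation}
such that any finitely many entries with $\alpha\ge1$ are, given the others, uniformly distributed subject to \eqref{interlace}.
\end{definition}

Definition~\ref{def:exp} restates that of \cite[Section 2.2]{BHW} for infinitely many curves.

\subsection{The extreme ensembles}\label{sec:1.2}
For $\mu>0$ let $\PP_\mu$ be the law of $t\mapsto(4\mu)^{-1}\cB^\alpha(4\mu t)$. By \cite{Wu} it is stationary, Gibbsian and determinantal, with correlation kernel
\[
K_\mu(s,x;t,y)=-\mathbf 1_{s<t}\,p_{t-s}(x,y)+y^\alpha\int_0^\mu e^{(s-t)u}g(ux)g(uy)\,u^\alpha du.
\]
Let $\Theta$ be the class of functions on $(0,\infty)$ of the form
\begin{equation}\label{def:theta}
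\theta(u)=b+(u-1)\Big(\kappa+\sum_{j\ge1}\frac1{(1+a_j)(u+a_j)}\Big),
\end{equation}
where $b\in\R$, $\kappa\ge0$, $0\le a_1\le a_2\le\dots\le\infty$ and $\sum_j(1+a_j)^{-2}<\infty$. The function $\Phi(u)=\exp(-\int_1^u\theta)$ extends to an entire function of Laguerre--P\'olya class with zeros $-a_j$. For $s,t<\theta(\infty)$ define
\begin{equation}\label{def:K}
K_\theta(s,x;t,y)=K_\mu(s,x;t,y)+\frac{y^\alpha}{2\pi\mathrm i}\int_0^\infty u^\alpha du\int_{\Gamma_\mu}dv\,\frac{\Phi(u)e^{su}}{\Phi(v)e^{tv}}\,\frac{g(ux)g(vy)}{u-v}.
\end{equation}
Here $\Gamma_\mu=\mu+e^{\pm2\pi\mathrm i/3}[0,\infty)$ is oriented upwards. We will see that $K_\theta$ does not depend on $\mu$. The parameter space is
\[
\Omega=(0,\infty)\sqcup\{\theta\in\Theta:\theta(\infty)=\infty\}.
\]
We identify $\mu\in(0,\infty)$ with the function equal to $-\infty$ on $(0,\mu)$ and to $+\infty$ on $(\mu,\infty)$. Convergence to an element of $\Omega$ means pointwise convergence, except at such a jump. To a finite or infinite configuration $\xi$ and $T>0$ we attach
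\[
\theta_{T,\xi}(u)=T-\sum_k\frac1{u+\xi_k/T^2}.
\]

For the exponential Gibbs property, let $\mathcal X$ be the set of sequences $0<x_1<x_2<\cdots$ with $\sum1/x_k<\infty$. Let $\mathcal C$ be the set of real sequences $c_1\ge c_2\ge\dots\ge0$. Put
\begin{equation}\label{def:H}
h_N(x;c)=\frac{\det[e^{-c_jx_i}]_{i,j\le N}}{\prod_{i<j\le N}(c_i-c_j)},\qquad
\cH(z_1,\dots,z_m)=\lim_{N\to\infty}\frac{h_N(z_1,\dots,z_m,x_{m+1},\dots;c)}{h_N(x;c)},
\end{equation}
with $h_N$ extended by continuity to coinciding $c_j$. We will show that there is a probability measure $\Pi_c(x,dy)$ under which, for every $m$, the vector $(y_1,\dots,y_m)$ has density $(-1)^m\partial_1\cdots\partial_m\cH$ on $\prod_{i\le m}(x_i,x_{i+1})$. Let $\QQ_{x,c}$ be the law of the Markov chain with kernel $\Pi_c$ started from $x$.

\subsection{Main results}
The growth conditions at the two ends of the time axis are
\begin{equation}\tag{$\mathrm S_\pm$}
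\liminf_{t\to\pm\infty}\bP\big(X_1(t)>|t|\big)=0.
\end{equation}
Both hold if $X_1(t)/|t|\to0$ in probability.

\begin{theorem}\label{thm:main}
Fix $\alpha\ge0$ and let $X$ be a squared Bessel Gibbsian line ensemble.
\begin{enumerate}
\item If $X$ satisfies $(\mathrm S_+)$ and $(\mathrm S_-)$, then $X(t)=\lambda^{-1}\cB^\alpha(\lambda t)$, where $\cB^\alpha$ is a Bessel line ensemble and $\lambda>0$ is a random variable independent of it.
\item For every $\omega\in\Omega$ there is an extreme Gibbsian law $\PP_\omega$ with correlation kernel $K_\omega$. The ensemble $X$ satisfies $(\mathrm S_+)$ if and only if its law is $\int_\Omega\PP_\omega\,\pi(d\omega)$ for a probability measure $\pi$. This measure is unique. It is the law of the limit of $\theta_{T,X(-T)}$, which exists almost surely along any sequence $T\uparrow\infty$.
\item Let $\theta\in\Omega\cap\Theta$. Under $\PP_\theta$ we have, in probability, $X_1(t)\to0$ as $t\to+\infty$ and $X_k(t)/t^2\to a_k$ as $t\to-\infty$. If $a_1=0$, the family $X_1(t)/(1+|t|)$, $t\le0$, is tight.
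\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:exp}
Let $Y$ be an exponential Gibbsian line ensemble. Almost surely $Y(0)\in\mathcal X$, the rates $c_k=\lim_{\alpha\to\infty}\alpha/Y_k(\alpha)$ exist, and $c\in\mathcal C$. Given $(Y(0),c)$, the law of $Y$ is $\QQ_{Y(0),c}$. Conversely, for every $(x,c)\in\mathcal X\times\mathcal C$ the law $\QQ_{x,c}$ is Gibbsian and has rates $c$ almost surely. Hence these are exactly the extreme Gibbsian laws.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $X$ and $Y$ be as in the two theorems.
\begin{enumerate}
\item If $X$ is stationary and ergodic, its law is $\PP_\mu$ for some $\mu>0$.
\item If $X_1(t)$ has the law of $\cB_1^\alpha(0)$ for each $t$, then $X$ is the Bessel line ensemble.
\item If $(\mathrm S_+)$ holds and $X_1(t)/t^2\to\infty$ in probability as $t\to-\infty$, then $\pi$ is carried by the affine functions.
\item If $Y(0)$ has the law of $\cB(0,t)$ and $\limsup_\alpha Y_1(\alpha)/\alpha=\infty$ almost surely, then $Y$ has the law of $\cB(\cdot,t)$.
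\end{enumerate}
\end{corollary}

\begin{remark}
The example $\theta(u)=u-1/u$ shows that $o(|t|)$ cannot be relaxed to $O(|t|)$ in Theorem~\ref{thm:main} (i), even at one end. Affine $\theta$ give the hard edge Pearcey process \cite{DF,KMW,DV}, so Corollary~\ref{cor:main} (iii) characterizes that process up to dilation and time shift.
\end{remark}

\begin{remark}
By time reversal, Theorem~\ref{thm:main} also classifies the ensembles satisfying $(\mathrm S_-)$. We do not classify those for which both conditions fail, as is expected for the hard edge tacnode process \cite{DV}.
\end{remark}

\subsection{The proof strategies}
The main step is to show that the Gibbs property and $(\mathrm S_+)$ force a specific Markov evolution. Removing the curves above $X_N$ bounds $X$ from above by $N$ non-intersecting squared Bessel processes. This bound already implies $\sum1/X_k(t)<\infty$, so that $X_{N+1}\gg N$. For the lower bound we compress the initial data into an interval $(0,L_N)$ with $N\ll L_N\ll X_{N+1}$. The compressed system does not reach the unknown ceiling $X_{N+1}$, and the compression changes $\sum_{k\le N}1/X_k$ only by $N/L_N$. The two bounds therefore have the same limit. We then send the starting time to $-\infty$ and use compactness of $\Theta$. No a priori rigidity estimate is needed. For Theorem~\ref{thm:exp} we cut the array at a height $L$ and sandwich ratios of volumes by log-supermodularity.

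Monotone comparison is a standard tool for line ensembles \cite{CH,Wu,AH}. Dimitrov and Matetski \cite{DM} showed that a Brownian Gibbsian ensemble is determined by the full law of its top curve. The infinite Markov evolution and its description by entire functions are due to Katori and Tanemura \cite{KT}; see \cite{AL} for related dynamics on Laguerre--P\'olya functions. Deformations of the hard edge Pearcey kernel appear in \cite{DF,Kua}, and the $\PP_\theta$ are analogous to the Airy wanderer ensembles of \cite{Dim}. Conditioning on a tail $\sigma$-field is the ergodic method of \cite{VK,OV}, and cutting a tableau at a height is the idea of the Young bouquet \cite{BO}.

\subsection*{Outline}
Section~\ref{sec:2} collects comparison estimates, and Section~\ref{sec:3} studies limits of the kernels $K_\theta$. The Markov property is proved in Section~\ref{sec:4}, Theorem~\ref{thm:main} in Section~\ref{sec:5} and Theorem~\ref{thm:exp} in Section~\ref{sec:6}. Appendix~\ref{sec:A} computes the kernel for finitely many curves.

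\subsection*{Notation}
We write $R_k=\sqrt{X_k}$, $\cF_s=\sigma(X(t):t\le s)$ and $\Delta(x)=\prod_{i<j}(x_j-x_i)$. The symbol $\preceq$ denotes stochastic domination. In Section~\ref{sec:2} an ensemble may live on an interval and may have finitely many curves, the missing ones being $+\infty$.

\section{Preliminaries}\label{sec:2}
We recall the finite system in Section~\ref{sec:2.1} and derive upper bounds for general Gibbsian ensembles in Section~\ref{sec:2.2}.

\subsection{The Free Evolution}\label{sec:2.1}
For $\xi\in\W^N$, the \emph{free evolution} $Z^\xi$ is the diffusion started from $\xi$ with transition density $\det[p_t(x_i,y_j)]\Delta(y)/\Delta(x)$; see \cite{KO}. It solves
\begin{equation}\label{SDE}
dZ_i=\sqrt{2Z_i}\,dB_i+\Big(\alpha+1+\sum_{j\ne i}\frac{2Z_i}{Z_i-Z_j}\Big)dt,
\end{equation}
so $\E\sum_i Z_i(t)=\sum_i\xi_i+N(N+\alpha)t$. Its bridges are the laws $\bP^{s,t,\vec x,\vec y,\infty}$, so it is Gibbsian. For integer $\alpha$ it is the process of squared singular values of an $(N+\alpha)\times N$ complex Brownian matrix. Expanding $g$ and using the Cauchy--Binet formula gives
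\begin{equation}\label{det}
\det[p_T(x_i,y_j)]=C_N\,T^{-N(N+\alpha)}\Delta(x)\Delta(y)\prod_jy_j^\alpha e^{-(x_j+y_j)/T}\;\mathcal I(x,y/T^2),
\end{equation}
where $\mathcal I$ is continuous and $\mathcal I(x,0)=\mathcal I(0,y)=1$. Define the time change
\[
\M_TX(t)=(1-t/T)^2X\big(t/(1-t/T)\big),\qquad t<T.
\]
Direct substitution in \eqref{def:p} shows that $\M_TZ^\xi$ is the Doob transform of $Z^\xi$ by the function $(T-t)^{-N(N+\alpha)}\exp(-\sum_i z_i/(T-t))$.

\begin{lemma}\label{lem:bridge}
Fix $\xi\in\W^N$ and $t>0$, and restrict $\bP^{0,T,\xi,\vec y,\infty}$ to $[0,t]$. This law converges in total variation to that of $Z^\xi$ if $T\to\infty$ and $\vec y/T^2\to0$. It converges to that of $\M_TZ^\xi$ if $T>t$ is fixed and $\vec y\to0$.
\end{lemma}
\begin{proof}
Its density with respect to the law of $Z^\xi$ is $\Delta(\xi)\det[p_{T-t}(z_i,y_j)]/(\Delta(z)\det[p_T(\xi_i,y_j)])$, where $z=Z^\xi(t)$. Apply \eqref{det} and Scheff\'e's lemma.
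\end{proof}

\subsection{Stochastic Monotonicity}\label{sec:2.2}
We use two facts from \cite{KR}. The first is Holley's criterion: if two densities satisfy $\rho(z\wedge z')\rho'(z\vee z')\ge\rho(z)\rho'(z')$, then $\rho\preceq\rho'$. The second is that marginals of a log-supermodular function are log-supermodular. Monotonicity in the boundary data in the next lemma is due to \cite{Wu}.

\begin{lemma}\label{lem:mono}
The law $\bP^{s,t,\vec x,\vec y,f}$ is stochastically nondecreasing in $\vec x$, $\vec y$, $f$ and $\alpha$.
\end{lemma}
\begin{proof}
The bridge of index $\alpha$ has density proportional to $\exp(-\frac{\alpha^2}4\int dr/X(r))$ with respect to the bridge of index $0$ \cite[Ch.~XI]{RY}. Sample $k$ bridges of index $0$ on a dyadic grid and replace the integral by its Riemann sum. Impose $z_{i+1}\ge z_i+\varepsilon$ and $z_k\le f-\varepsilon$ on the grid. Holley's criterion holds for the resulting densities, because $p_t(x,y)$ and $e^{-\alpha^2/x}$ are log-supermodular in $(x,y)$ and in $(\alpha,x)$, and the constraints are preserved by $\wedge$ and $\vee$. Refine the grid and then let $\varepsilon\to0$.
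\end{proof}

\begin{lemma}\label{lem:upper}
Let $\ell$ be the affine function with $\ell(s)=\sqrt{x_k}$ and $\ell(t)=\sqrt{y_k}$. Let $J$ be the set of points of $[s,t]$ within distance $d$ of one given endpoint. Under $\bP^{s,t,\vec x,\vec y,f}$,
\[
\big\|\sup\nolimits_J(R_k-\ell)_+\big\|_{L^4}\le C\sqrt{kd},\qquad C=C(\alpha).
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:mono} we may take $f=\infty$ and $\alpha$ an integer, and it suffices to treat almost every $\vec y$. Then $R_k$ is the operator norm of a Brownian matrix, conditioned on its final singular values. This matrix is the linear interpolation of its endpoints plus an independent Brownian bridge $\Xi$ from $0$ to $0$. Hence $R_k\le\ell+\|\Xi\|$. The claim follows from Doob's inequality and the bound $C\sqrt k$ on the $L^4$ norm of the operator norm of a $(k+\alpha)\times k$ standard Gaussian matrix.
\end{proof}

\begin{lemma}\label{lem:dip}
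Let $X$ be Gibbsian. Let $J$ be a compact interval of length $d$ with endpoint $r$, and let $q$ be a time on the other side of $r$. For $M,\eta>0$,
\begin{equation}\label{dip}
\bP\Big(\min_JR_k<M,\ R_k(r)>M+\frac{d}{|q-r|}R_k(q)+\eta\Big)\le\frac{C\sqrt{kd}}\eta.
\end{equation}
\end{lemma}
\begin{proof}
Take a finite set $D\subset J$, and let $\tau$ be the point of $D$ farthest from $r$ at which $R_k<M$. The event $\{\tau=t\}$ depends only on the curves outside the open interval between $q$ and $t$. Resample $X_{\le k}$ on that interval. In Lemma~\ref{lem:upper} we then have $\ell(r)\le M+dR_k(q)/|q-r|$, so Markov's inequality gives the bound conditionally on $\tau=t$. Sum over $t$ and let $D$ increase to a dense set.
\end{proof}

\begin{lemma}\label{lem:free}
Let $X$ be Gibbsian, and suppose that $X_k(s_n)/s_n^2\to0$ in probability along some $s_n\to\infty$.
\begin{enumerate}
\item Given $\cF_s$, we have $X_{\le k}(s+\cdot)\preceq Z^\xi$ for any $\cF_s$-measurable $\xi\in\W^k$ with $\xi\ge X_{\le k}(s)$.
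\item For all $r$ and $d,M>0$,
\begin{equation}\label{dip2}
\bP\big(\min\nolimits_{[r-d,r]}R_k<M,\ R_k(r)>2M\big)\le C\sqrt{kd}/M.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), resample on $[s,s_n]$, raise the boundary data by Lemma~\ref{lem:mono}, and use Lemma~\ref{lem:bridge}. For (ii), take $q=s_n\to\infty$ and $\eta=M/2$ in \eqref{dip}.
\end{proof}

Lemma~\ref{lem:free} applies in particular to free evolutions. We also record a consequence of \eqref{dip2}. If \eqref{dip2} holds for all $k$ and $\sum_k1/X_k(r)<\infty$ almost surely, then
\begin{equation}\label{high}
k^{-1}\min\nolimits_{[r-d,r]}X_k\to\infty\quad\text{in probability}.
\end{equation}
Indeed $X_k(r)/k\to\infty$, so $\limsup_k\bP(\min R_k<\Lambda\sqrt k)\le C\sqrt d/\Lambda$. The left side is nondecreasing in $\Lambda$, so it vanishes.

\section{Correlation Kernels}\label{sec:3}
We first relate $K_\theta$ to the free evolution. We then determine all possible limits of the associated processes.

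\subsection{Finitely Many Curves}
For $\theta\in\Theta$ we have $\theta'(u)=\kappa+\sum_j(u+a_j)^{-2}$. Thus $\theta$ is nondecreasing and concave, while $\sigma(u)=u^2\theta'(u)$ is nondecreasing. In particular,
\begin{equation}\label{harnack}
\min(1,u^{-2})\,\theta'(1)\le\theta'(u)\le\max(1,u^{-2})\,\theta'(1).
\end{equation}
Call $\theta$ \emph{elementary} if $\theta(u)=T-\sum_{j\le N}(u+a_j)^{-1}$ with $T\in\R$ and $\vec a\in\W^N$.

\begin{lemma}\label{lem:closure}
Every $\theta\in\Theta$ is a pointwise limit of elementary functions. If $\theta_n\in\Theta$ converge pointwise to a finite function $\theta$, then $\theta\in\Theta$ and $a_j^n\to a_j$ for each $j$.
\end{lemma}
\begin{proof}
For the first claim, truncate and perturb the $a_j$, and replace the term $\kappa$ by $n$ poles near $-\sqrt{n/\kappa}$. For the second, concavity shows that $\theta_n'(1)$ is bounded, so $(1+a_j^n)^{-2}\le C/j$. Pass to a subsequence along which $\theta'_n(1)$ and all $a_j^n$ converge. In \eqref{def:theta}, the terms with $j>J$ equal $(1+a_j^n)^{-2}(1+O(J^{-1/2}))$. Hence the limit has the form \eqref{def:theta}. Its $a_j$ are determined by its poles, so they do not depend on the subsequence.
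\end{proof}

For elementary $\theta$ put $X^\theta(t)=(T-t)^2Z^{\vec a}(1/(T-t))$, $t<T$. By scaling,
\begin{equation}\label{key}
\M_T\big[Z^\xi(T+\cdot)\big]\overset{(d)}=X^{\theta_{T,\xi}},\qquad\qquad
\mu X^\theta(t_0+\cdot/\mu)\overset{(d)}=X^{\tilde\theta},\quad\tilde\theta(u)=\mu(\theta(\mu u)-t_0).
\end{equation}
The next lemma is a form of the kernel in \cite{KT}. It is proved in Appendix~\ref{sec:A}.

\begin{lemma}\label{lem:kernel}
For elementary $\theta$ and any $\mu>0$, the process $X^\theta$ is determinantal with kernel \eqref{def:K}.
\end{lemma}

\subsection{Scaling Limits}
Fix $\mu>0$, put $\chi(r)=r-\log(1+r)$, and define
\[
H(r)=\int_\mu^{\mu+r}(\theta(u)-\theta(\mu))\,du=\frac{\kappa r^2}2+\sum_j\chi\Big(\frac r{\mu+a_j}\Big).
\]

\begin{lemma}\label{lem:bound}
For $u>0$, $v\in\Gamma_\mu$ and $r=|v-\mu|$,
\[
\Big|\frac{\Phi(u)e^{su}}{\Phi(v)e^{tv}}\Big|\le\exp\Big((s-t)\mu+(s-\theta(\mu))(u-\mu)-H(|u-\mu|)+\tfrac12(t-\theta(\mu))r-\tfrac12H(r)\Big).
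\]
\end{lemma}
\begin{proof}
With $E(z)=(1+z)e^{-z}$ we have
\[
\Phi(\mu+z)=\Phi(\mu)e^{-\theta(\mu)z-\kappa z^2/2}\prod_jE\big(z/(\mu+a_j)\big).
\]
For real $z>-1$, $\log E(z)=-\chi(z)\le-\chi(|z|)$. For $z=re^{\pm2\pi\mathrm i/3}$ we have $\operatorname{Re}z=-r/2$, $\operatorname{Re}z^2=-r^2/2$, and
\[
2\log|E(z)|=r+\log(1-r+r^2)=\chi(r)+\log(1+r^3)\ge\chi(r).\qedhere
\]
\end{proof}

Note that $H(r)/r\to\theta(\infty)-\theta(\mu)$ and $|g(z)|\le Ce^{2\sqrt{|z|}}$, and that $|u-v|^{-1}$ is locally integrable on $(0,\infty)\times\Gamma_\mu$. So \eqref{def:K} converges absolutely for $s,t<\theta(\infty)$.

Now let $\theta_n\to\theta$ in $\Theta$. Then $\Phi_n\to\Phi$ on $\mathbb C$ by Vitali's theorem, since $|E(z)|\le e^{|z|^2/2}$. For each $\tau<\theta(\infty)$ and large $n$ we have $H_n(r)\ge(\tau-\theta_n(\mu))r-C$. By dominated convergence, $K_{\theta_n}\to K_\theta$ locally uniformly in $x,y\ge0$ and $s,t<\theta(\infty)$.

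By Hadamard's inequality, such convergence implies convergence of the point processes on $[0,\infty)$ at finitely many times. It therefore implies convergence in law of their ordered points in $[0,\infty]$. This is what convergence of processes means in this section. The observation times may vary with $n$, provided they have distinct limits.

Lemmas~\ref{lem:closure} and~\ref{lem:kernel} now define, for every $\theta\in\Theta$, the finite-dimensional laws of a process $X^\theta$ with kernel $K_\theta$. These laws are continuous in $\theta$ and in the times, and the second identity in \eqref{key} persists. At a fixed time the finite points are almost surely distinct and positive, because the correlation functions are Lebesgue densities.

For $\xi\in\mathcal X$ we define $Z^\xi$ by the first identity in \eqref{key}. By continuity,
\begin{equation}\label{cont}
Z^{\xi^n}\to Z^\xi\quad\text{whenever $\xi^n_j\to\xi_j$ for all $j$ and }\sum\nolimits_j1/\xi_j^n\to\sum\nolimits_j1/\xi_j.
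\end{equation}
In particular $Z^\xi$ does not depend on the $T$ used to define it.

\begin{lemma}\label{lem:limits}
Let $\theta_n\in\Theta$.
\begin{enumerate}
\item If $\theta_n(\mu_n)=t_n$ and $\sigma_n(\mu_n)\to\infty$, then $\mu_nX^{\theta_n}(t_n+\cdot/\mu_n)$ converges to $\PP_1$.
\item If $\limsup_n\theta_n(u)\le\tau$ for all $u$, and $\tau<t<\theta_n(\infty)$, then $X_1^{\theta_n}(t)\to0$ in probability.
\item If $\theta_n(u)\to+\infty$ for all $u$, then $X_1^{\theta_n}(0)\to\infty$ in probability.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By \eqref{key} we may take $\mu_n=1$ and $t_n=0$. Use $\mu=1$ in \eqref{def:K}. By \eqref{harnack}, $H_n\ge\sigma_n(1)\chi$. So the double integral tends to $0$ by Lemma~\ref{lem:bound}.

(ii) Take $t'\in(\tau,t)$, and let $\mu_n'=\theta_n^{-1}(t')$ and $\mu_n=\theta_n^{-1}(t)$. Both tend to infinity. Moreover
\[
t-t'=\int_{\mu_n'}^{\mu_n}\sigma_n(u)u^{-2}du\le\sigma_n(\mu_n)/\mu_n',
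\]
so $\sigma_n(\mu_n)\to\infty$. By (i), $\mu_nX_1^{\theta_n}(t)$ is tight.

(iii) By Lemma~\ref{lem:free} (i), adding particles to a free evolution lowers its first curve. Passing to the limit, $X_1^{\theta-m/u}(0)\preceq X_1^\theta(0)$ for $m\in\mathbb N$. Fix $\varepsilon>0$ and let $m_n=\lfloor\varepsilon\theta_n(\varepsilon)\rfloor\to\infty$. The function $\hat\theta_n=\theta_n-m_n/u$ has a zero $\mu_n\le\varepsilon$, and $\hat\sigma_n\ge m_n$. By (i), $\mu_nX_1^{\hat\theta_n}(0)$ converges to a positive random variable whose law does not depend on $\varepsilon$. Let $\varepsilon\to0$.
\end{proof}

\begin{proposition}\label{pro:compact}
Suppose $\theta_n(\infty)\to\infty$ and $X^{\theta_n}$ converges to a process $X$ with $0<X_1(t)<\infty$ almost surely for every $t$. Then a subsequence of $\theta_n$ converges to some $\omega\in\Omega$, and $X$ has kernel $K_\omega$.
\end{proposition}
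\begin{proof}
By Helly's theorem we may assume that $\theta_n\to\theta$ pointwise in $[-\infty,\infty]$. We may also assume that $\theta_n'(1)$ is either bounded or tends to infinity. By Lemma~\ref{lem:limits} (ii) and (iii), $\sup\theta=\infty$ and $\theta\not\equiv\infty$.

If $\theta_n'(1)$ is bounded, then $\theta$ is finite by \eqref{harnack}, and Lemma~\ref{lem:closure} gives $\theta\in\Omega\cap\Theta$. Otherwise $\theta_n'\to\infty$ locally uniformly, so $\theta$ jumps from $-\infty$ to $+\infty$ at some $\mu\in(0,\infty)$. The zeros of $\theta_n$ then converge to $\mu$, and Lemma~\ref{lem:limits} (i) applies.
\end{proof}

\section{Markov Property}\label{sec:4}
This section contains the main step of the proof of Theorem~\ref{thm:main}.

\begin{proposition}\label{pro:markov}
Let $X$ be Gibbsian and satisfy $(\mathrm S_+)$. For every $s$, almost surely $X(s)\in\mathcal X$. Given $\cF_s$, the process $X(s+\cdot)$ has the finite-dimensional laws of $Z^{X(s)}$.
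\end{proposition}

We begin by transferring the growth condition from the first curve to all curves.

\begin{lemma}\label{lem:all}
Suppose $t_n\to\infty$ and $\bP(X_1(t_n)>t_n)\to0$. Then $X_k(t_n/2)/t_n$ is tight for every $k$.
\end{lemma}
\begin{proof}
Let $\vec e=(1,\dots,k)$ and consider $\bP^{0,1,\delta\vec e,\delta\vec e,\infty}$ as $\delta\to0$. By \eqref{det}, the density at time $1/2$ converges pointwise to a positive multiple of $\Delta(z)^2\prod z_j^\alpha e^{-4z_j}$. By Fatou's lemma, the event $X_1(1/2)>1$ has probability at least $2\beta$ for some $\beta>0$ and all small $\delta$. By Lemma~\ref{lem:upper} there is $\Lambda$ such that $X_k$ reaches $\Lambda$ with probability at most $\beta$. Thus
\[
\bP^{0,1,\delta\vec e,\delta\vec e,\Lambda}\big(X_1(1/2)>1\big)\ge\beta\qquad\text{for all small }\delta.
\]
Let $J_n=[t_n/2,3t_n/2]$ and resample $X_{\le k}$ on $J_n$. Scaling and Lemma~\ref{lem:mono} give
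\[
\bP(X_1(t_n)>t_n)\ge\beta\,\bP\big(\min\nolimits_{J_n}X_{k+1}\ge\Lambda t_n\big).
\]
So the last probability tends to $0$. Now apply \eqref{dip} to the curve $k+1$, with $J=J_n$, $r=t_n/2$, $q=0$, $M=\sqrt{\Lambda t_n}$, and $\eta$ a large multiple of $\sqrt{t_n}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:markov}]
By Lemma~\ref{lem:all}, Lemma~\ref{lem:free} applies for every $k$. Let $F$ be a nondecreasing continuous function of finitely many $[0,\infty]$-valued coordinates at positive times. Such functions determine finite-dimensional laws. Write $\xi=X(s)$. For large $N$,
\begin{equation}\label{up}
\E[F(X(s+\cdot))\mid\cF_s]\le\E F(Z^{\xi_{\le N}}),
\end{equation}
where the expectation on the right is taken with $\xi$ fixed.

Suppose $\sum1/\xi_j=\infty$. Then $\theta_{1,\xi_{\le N}}\to-\infty$ pointwise, so $Z_1^{\xi_{\le N}}(1)\to0$ by \eqref{key} and Lemma~\ref{lem:limits} (ii). By \eqref{up} this forces $X_1(s+1)=0$. Hence $X(s)\in\mathcal X$ almost surely, for every $s$. By \eqref{cont}, the right side of \eqref{up} converges to $\E F(Z^\xi)$.

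It remains to prove the reverse inequality. Take $T$ larger than the times involved in $F$. By \eqref{high} there are numbers $L_N$ with $L_N/N\to\infty$ such that the event
\[
\mathsf E_N=\big\{\min\nolimits_{[s,s+T]}X_{N+1}>4L_N\big\}
\]
has probability tending to $1$. Define the compressed configuration
\[
\xi_j^N=(1/\xi_j+1/L_N)^{-1}<\min(\xi_j,L_N),\qquad j\le N.
\]
Resample $X_{\le N}$ on $[s,s+T]$. On $\mathsf E_N$, Lemma~\ref{lem:mono} shows that the conditional law dominates $\bP^{0,T,\xi^N,\vec y,4L_N}$ for all small $\vec y$. By Lemma~\ref{lem:upper}, the latter is within total variation distance $C\sqrt{NT/L_N}$ of $\bP^{0,T,\xi^N,\vec y,\infty}$. Letting $\vec y\to0$ and using Lemma~\ref{lem:bridge}, we obtain
\[
\E[F(X(s+\cdot))\mid\cF_s]\ge\E F(\M_TZ^{\xi^N})-2\|F\|_\infty\Big(\bP(\mathsf E_N^c\mid\cF_s)+C\sqrt{NT/L_N}\Big).
\]
We have $\xi_j^N\to\xi_j$, and $\sum_{j\le N}1/\xi_j^N=\sum_{j\le N}1/\xi_j+N/L_N\to\sum_j1/\xi_j$. By \eqref{cont}, the right side converges in probability to $\E F(\M_TZ^\xi)$. As $T\to\infty$, this converges to $\E F(Z^\xi)$.
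\end{proof}

\section{Squared Bessel Gibbs Property}\label{sec:5}
In this section we prove Theorem~\ref{thm:main}. The remaining ingredient is the following existence statement, whose proof is deferred to Section~\ref{sec:5.2}.

\begin{proposition}\label{pro:exist}
Let $\theta\in\Omega\cap\Theta$. There is a Gibbsian law $\PP_\theta$ with kernel $K_\theta$. Under this law, $\theta_{T,X(-T)}(u)\to\theta(u)$ in probability as $T\to\infty$, for each $u$. If $a_1=0$, then $X_1(-T)/(1+T)$, $T\ge0$, is tight.
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:main}}
We use the following observation twice:
\begin{equation}\label{cancel}
\text{if $U,V>0$ are independent and }UV\overset{(d)}=U,\text{ then }V=1.
\end{equation}
Indeed, the characteristic function of $\log V$ equals $1$ near the origin.

Let $\theta\in\Omega\cap\Theta$. Applying Lemma~\ref{lem:limits} (ii) to $\theta-t_n$ with $t_n\to\infty$ shows that $X_1(t)\to0$ in probability under $\PP_\theta$. Hence every mixture of the $\PP_\omega$ is Gibbsian and satisfies $(\mathrm S_+)$. The map $\omega\mapsto\PP_\omega$ is injective. Indeed, the $\PP_\theta$ are distinct by Proposition~\ref{pro:exist} and are not stationary, while the $\PP_\mu$ are distinct dilations of one stationary law.

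Now let $X$ satisfy $(\mathrm S_+)$ and write $\theta_T=\theta_{T,X(-T)}$. By Proposition~\ref{pro:markov} and \eqref{key}, given $\cF_{-T}$, the process $\M_TX$ has the finite-dimensional laws of $X^{\theta_T}$. Fix $T_n\uparrow\infty$. By backward martingale convergence, the conditional laws of $X$ given $\cF_{-T_n}$ almost surely converge weakly on path space to the conditional law $\bP_*$ given $\bigcap_T\cF_{-T}$. The maps $\M_{T_n}$ converge to the identity, so $X^{\theta_{T_n}}$ converges to $\bP_*$.

By Proposition~\ref{pro:compact}, every subsequence of $\theta_{T_n}$ has a further subsequence converging to some $\omega$ with $\PP_\omega=\bP_*$. By injectivity, the whole sequence converges to a single $\omega$, which does not depend on $(T_n)$. Given $\omega$, the law of $X$ is $\PP_\omega$.

For uniqueness of $\pi$, we check that this limit equals $\omega$ almost surely under each $\PP_\omega$. For $\PP_\theta$ this is Proposition~\ref{pro:exist}. The decomposition of $\PP_\mu$ gives no weight to $\Theta$, since $X_1(t)\to0$ under the $\PP_\theta$ and $\PP_\mu$ is stationary. So it is a mixture of dilations of $\PP_\mu$, and \eqref{cancel} shows that the mixture is trivial. Finally, a Gibbsian law that is absolutely continuous with respect to $\PP_\omega$ satisfies $(\mathrm S_+)$ and has parameter $\omega$ almost surely. So $\PP_\omega$ is extreme. This proves (ii).

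For (iii), only the limit of $X_k(-T)/T^2$ remains. It follows from $\theta_T\to\theta$ and Lemma~\ref{lem:closure}.

For (i), assume also $(\mathrm S_-)$. Time reversal preserves the Gibbs property. Lemma~\ref{lem:all} therefore gives $T_n\uparrow\infty$ with $X_k(-T_n)/T_n^2\to0$ in probability for all $k$. Then
\[
\theta'_{T_n}(1)=\sum_k\big(1+X_k(-T_n)/T_n^2\big)^{-2}\to\infty\quad\text{in probability}.
\]
On the event $\omega\in\Theta$, concavity keeps $\theta_{T_n}'(1)$ bounded. So $\omega=\mu\in(0,\infty)$ almost surely, and we take $\lambda=4\mu$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:main} (i)--(iii)]
In (i) and (ii), both growth conditions hold. In (i), the variable $\lambda$ is invariant under time shifts, hence constant. In (ii), \eqref{cancel} gives $\lambda=1$. In (iii), the hypothesis excludes the $\PP_\mu$ and, by Theorem~\ref{thm:main} (iii), forces $a_1=\infty$.
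\end{proof}

\subsection{Proof of Proposition~\ref{pro:exist}}\label{sec:5.2}
Choose elementary $\theta_n\to\theta$, with parameters $T_n$ and $\vec a^{\,n}$. Since $\theta(\infty)=\infty$, we have $T_n\to\infty$. Let $Z^n$ be the free evolution started from $T_n^2\vec a^{\,n}$ at time $-T_n$. By \eqref{key}, $Z^n$ converges to $X=X^\theta$ in finite-dimensional laws. Put $\vartheta^n_T=\theta_{T,Z^n(-T)}$, so that $\vartheta^n_{T_n}=\theta_n$.

\begin{lemma}\label{lem:ito}
For $u,\varepsilon>0$ we have $\lim_{T\to\infty}\limsup_n\bP(|\vartheta_T^n(u)-\theta(u)|>\varepsilon)=0$.
\end{lemma}
\begin{proof}
Let $S_t(w)=\sum_j(w+Z_j^n(t))^{-1}$. Applying It\^o's formula to \eqref{SDE} and symmetrizing the interaction term gives
\[
dS=\big(S^2+(2wS+\alpha)\partial_wS\big)dt+d\mathcal M,\qquad d\langle\mathcal M\rangle=\sum_j\frac{2Z_j^n}{(w+Z_j^n)^4}\,dt\le-\frac2w\,\partial_wS\,dt.
\]
We have $\vartheta=T-T^2S_{-T}(uT^2)$. In the time variable $\tau=1/T$, the last display becomes
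\[
d\vartheta=-\big(\vartheta^2+(2u\vartheta-\alpha)\partial_u\vartheta\big)d\tau+d\widetilde{\mathcal M},\qquad d\langle\widetilde{\mathcal M}\rangle\le\frac2u\,\partial_u\vartheta\,d\tau.
\]
Stop when $|\vartheta(1/2)|+|\vartheta(1)|$ reaches $\Lambda=|\theta(1/2)|+|\theta(1)|+1$. Until then $\vartheta'(1)\le2\Lambda$ by concavity. By \eqref{harnack}, the coefficients above are then bounded for each $u$, uniformly in $n$. So the stopped process at time $\tau$ is within $O(\sqrt\tau)$ of $\theta_n(u)$ in $L^2$. Taking $u=1/2$ and $u=1$ shows that stopping occurs before $\tau$ with probability $O(\tau)$.
\end{proof}

\begin{lemma}\label{lem:nomass}
For each $T>0$, almost surely $\sum_k1/X_k(-T)<\infty$, and $\vartheta_T^n(u)\to\theta_{T,X(-T)}(u)$ in law.
\end{lemma}
\begin{proof}
By Skorokhod's theorem, along a subsequence we may assume that $Z^n(-T)\to X(-T)$ coordinatewise and that $\vartheta_T^n(1)$ converges in $[-\infty,T]$. If this limit is $-\infty$, then $\vartheta_T^n\to-\infty$ everywhere, and we set $\gamma=\infty$. Otherwise $\sum1/X_k(-T)<\infty$ by Fatou's lemma, and $\vartheta_T^n(u)\to\theta_{T,X(-T)}(u)-\gamma$ for some $\gamma\ge0$. This $\gamma$ does not depend on $u$, because $(1+z)/(u+z)\to1$ as $z\to\infty$. In both cases $\limsup_n\vartheta_T^n\le T-\gamma$.

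Fix $\varepsilon>0$. On $\{\gamma>\varepsilon\}$, the Markov property, \eqref{key} and Lemma~\ref{lem:limits} (ii) give $\M_TZ_1^n(T-\varepsilon)\to0$ in conditional probability. But $X_1$ is almost surely positive at any fixed time. Hence $\gamma=0$ almost surely.
\end{proof}

The two lemmas give $\theta_{T,X(-T)}(u)\to\theta(u)$ in probability. By shifting $\theta$, they also give $\sum1/X_k(r)<\infty$ at every fixed time $r$.

If $X_k(-T)=\infty$, then $\theta_{T,X(-T)}(1)\ge T-k$. So $\bP(X_k(-T)=\infty)\to0$ as $T\to\infty$. Lemma~\ref{lem:free} (i), applied to $Z^n$ at time $-T$, then shows that $Z_k^n(t)$ is tight in $n$ for all $k$ and $t$.

Next we prove tightness on path space. Write $R=\sqrt{Z_k^n}$ and let $-A\le s<t\le A$. Lemma~\ref{lem:upper} on $[s,A+1]$ and on $[-A-1,t]$ gives
\[
|R(t)-R(s)|\le(t-s)\big(R(-A-1)+R(A+1)\big)+\zeta,\qquad\|\zeta\|_{L^4}\le C\sqrt{k(t-s)}.
\]
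Kolmogorov's criterion applies on the event that the two values $R(\pm(A+1))$ are bounded. So $Z^n$ converges on path space to a continuous version of $X$.

The bound \eqref{dip2} holds for $Z^n$ and passes to the limit, so \eqref{high} holds for $X$. Fix $s<t$. The events $\{\min_{[s,t]}X_{k+1}>0\}$ therefore increase to an event of probability one. On the $k$-th of them, the boundary data of $X_{\le k}$ are admissible for $\bP^{s,t,\vec x,\vec y,f}$. This law is weakly continuous at admissible data, because bridges depend continuously on their endpoints and almost surely do not touch each other or $f$ without crossing \cite[Section 2]{Wu}. So on that event the resampling identity for $k$ curves passes to the limit, and it implies the identity for fewer curves. Letting $k\to\infty$ proves the Gibbs property, and with it $0<X_1<X_2<\cdots$ at all times.

Finally, suppose $a_1=0$. Lemma~\ref{lem:upper} on $[-T_n,0]$ gives
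\[
\sqrt{Z_1^n(-T)}\le\sqrt{Z_1^n(0)}+T\sqrt{a_1^n}+\zeta,\qquad\|\zeta\|_{L^4}\le C\sqrt T.
\]
Since $a_1^n\to0$, the last assertion follows. \qed

\section{Exponential Gibbs Property}\label{sec:6}
In this section $\alpha$ is the discrete time variable. We study uniformly distributed finite arrays in Section~\ref{sec:6.1}, and prove Theorem~\ref{thm:exp} in Section~\ref{sec:6.2}.

\subsection{Finite Arrays}\label{sec:6.1}
Let $x_1<\dots<x_n<L$, and let $\lambda_1>\dots>\lambda_n\ge1$ be integers. Let $\UU_{x,\lambda,L}$ be the uniform law on arrays $Y_k(\alpha)<L$, $0\le\alpha<\lambda_k$, that satisfy \eqref{interlace} and $Y(0)=x$. Integrating one column at a time shows that the volume of this set is
\[
V_\lambda(x)=\det\big[(L-x_i)^{\lambda_j-1}/(\lambda_j-1)!\big]_{i,j\le n}.
\]
The same computation shows that, for $m<n$, the vector $Y_{\le m}(1)$ has density
\begin{equation}\label{step}
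(-1)^m\partial_1\cdots\partial_mV_\lambda(y_1,\dots,y_m,x_{m+1},\dots,x_n)/V_\lambda(x)\quad\text{on }\prod\nolimits_{i\le m}(x_i,x_{i+1}).
\end{equation}
Entries outside a shape impose only upper bounds on the entries inside it. By Holley's criterion,
\begin{equation}\label{shape}
\UU_{x,\lambda,L}\big|_{\lambda'}\preceq\UU_{x,\lambda',L}\qquad\text{whenever }\lambda'\subset\lambda.
\end{equation}

Consider increasing vectors $z\le z'$ of length $m$, with entries below $x_{m+1}$, and put
\[
\rho_N(z',z;x,c)=h_N(z',x_{m+1},\dots;c)/h_N(z,x_{m+1},\dots;c).
\]

\begin{lemma}\label{lem:ratio}
The ratio $\rho_N$ is nondecreasing in $x_{m+1},\dots,x_N$, and nonincreasing in $c$ and in $N$. Adding $\varepsilon$ to all $c_j$ multiplies it by $\exp(-\varepsilon\sum(z_i'-z_i))$. For $(x,c)\in\mathcal X\times\mathcal C$, the limit $\cH$ in \eqref{def:H} exists locally uniformly on $\mathbb C^m$ and is positive on $\{z_1<\dots<z_m<x_{m+1}\}$. Moreover
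\begin{equation}\label{growth}
\lim_{s\to\infty}s^{-1}\log\cH(x_1-s,\dots,x_m-s)=c_1+\dots+c_m.
\end{equation}
\end{lemma}
\begin{proof}
Up to factors depending on one coordinate, $\det[e^{x_iv_j}]$ is the Karlin--McGregor density of Brownian motions killed at collision. It is a limit of marginals of log-supermodular densities on time grids. So it is log-supermodular on pairs of increasing vectors $(x,v)$. With $v=-c$ this gives the monotonicity in $x$ and $c$, and letting $x_N\to\infty$ gives $\rho_N\le\rho_{N-1}$. The shift rule is immediate.

By the Harish-Chandra--Itzykson--Zuber formula, $h_N(x;c)$ is a constant times
\[
\Delta(x)\int_{\mathcal U(N)}\exp\Big(-\sum_ix_iW_i\Big)dU,\qquad W_i=(U\operatorname{diag}(c)U^*)_{ii}.
\]
The quotient in \eqref{def:H} therefore equals
\begin{equation}\label{hciz}
\frac{\Delta(z)}{\Delta(x_{\le m})}\prod_{i\le m<k\le N}\frac{x_k-z_i}{x_k-x_i}\;\E\exp\Big(-\sum_{i\le m}(z_i-x_i)W_i\Big)
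\end{equation}
for a tilted Haar measure. Here $W_i\ge0$ and $\sum_{i\le m}W_i\le c_1+\dots+c_m$. Since $\sum1/x_k<\infty$, these entire functions are locally bounded, and are locally bounded below on the stated set. They are monotone in $N$ for $z\ge x_{\le m}$, so they converge by Vitali's theorem.

The upper bound in \eqref{growth} follows from \eqref{hciz}, in which the product is $e^{o(s)}$. At $z=x_{\le m}-s$ the quotient is nondecreasing in $N$, and it equals $e^{s(c_1+\dots+c_m)}$ for $N=m$. This gives the lower bound.
\end{proof}

From now on $x\in\mathcal X$ and $n=n(L)=\#\{k:x_k<L\}$, which is $o(L)$. The shape $\lambda$ has $n$ parts and depends on $L$, and $L\to\infty$ along a sequence. For any $c\in\mathcal C$, the shapes
\begin{equation}\label{choice}
\lambda_j=\lfloor c_jL\rfloor+n-j+1
\end{equation}
satisfy $\lambda_j/L\to c_j$ for all $j$.

\begin{lemma}\label{lem:onestep}
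If $\lambda_j/L\to c_j<\infty$ for each $j$, then the law of $Y(1)$ under $\UU_{x,\lambda,L}$ converges to $\Pi_c(x,\cdot)$. In particular, $\Pi_c$ is a probability kernel. If $c\le c'$, then $\Pi_{c'}(x,\cdot)\preceq\Pi_c(x,\cdot)$, with equality only when $c=c'$.
\end{lemma}
\begin{proof}
Put $\tilde u=-L\log(1-u/L)\ge u$ and $\tilde c_j=(\lambda_j-1)/L$. Then $V_\lambda(x)$ is proportional to $\det[e^{-\tilde c_j\tilde x_i}]$. Let $z=x_{\le m}$, and let $z'\ge z$ be increasing with $z'_m<x_{m+1}$. We have
\[
V_\lambda(z',x_{m+1},\dots)/V_\lambda(x)=\rho_n(\tilde z',\tilde z;\tilde x,\tilde c).
\]
The sequences $\tilde c$ and $c$ are nonincreasing and $c$ is convergent. Hence, for large $L$, we have $\tilde c_j\le c_j+\varepsilon$ for all $j\le n$ simultaneously. For fixed $N$, Lemma~\ref{lem:ratio} gives
\[
e^{-\varepsilon\sum(\tilde z_i'-\tilde z_i)}\rho_n(\tilde z',\tilde z;x,c)\le\rho_n(\tilde z',\tilde z;\tilde x,\tilde c)\le\rho_N(\tilde z',\tilde z;\tilde x,\tilde c).
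\]
Let $L\to\infty$, and then $N\to\infty$ and $\varepsilon\to0$. The middle term converges to $\cH(z')$. This convergence holds on the whole closed box $\prod[x_i,x_{i+1}]$, since at its remaining points both functions vanish. By \eqref{step}, the probability of a sub-box is an alternating sum of these values at its corners. This proves the convergence.

The domination follows from \eqref{shape} and \eqref{choice}. The entire function $\cH$ vanishes whenever some $z_i=x_{m+1}$, so it is determined by $\partial_1\cdots\partial_m\cH$ on a box. By \eqref{growth}, $\Pi_c(x,\cdot)$ therefore determines $c$.
\end{proof}

\begin{lemma}\label{lem:speed}
Suppose $\UU_{x,\lambda,L}$ converges weakly to the law of an array $Y$, and $\lambda_k/L\to c_k\in(0,\infty)$ for some $k$. Then $\limsup_\alpha Y_k(\alpha)/\alpha\le1/c_k$ almost surely.
\end{lemma}
\begin{proof}
Apply \eqref{shape} with $\lambda_j'=\lambda_k+k-j$, $j\le k$. For this shape, $V_{\lambda'}(x)$ is proportional to $\Delta(x)\prod_{i\le k}(L-x_i)^{\lambda_k-1}$. So $\UU_{x,\lambda',L}$ converges to the Markov chain with transition density $c_k^ke^{-c_k\sum(y_i-x_i)}\Delta(y)/\Delta(x)$ on interlacing pairs. By \cite[Lemma 3.3]{BHW}, this is the eigenvalue chain of $\operatorname{diag}(x_{\le k})+c_k^{-1}\sum_{i\le\alpha}v_iv_i^*$, where the $v_i$ are independent standard complex Gaussian vectors. Its largest eigenvalue is asymptotic to $\alpha/c_k$ by the law of large numbers.
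\end{proof}

\subsection{Proof of Theorem~\ref{thm:exp}}\label{sec:6.2}
Let $Y$ be Gibbsian and write $x=Y(0)$. Resample the entries with $k+\alpha\le N$ and $\alpha\ge1$. As in \eqref{shape}, they are dominated by the uniform array of shape $(N,\dots,1)$. By \eqref{step},
\[
\bP(Y_1(1)>z\mid x)\le\prod_{k=2}^N\frac{x_k-z}{x_k-x_1},\qquad x_1<z<x_2.
\]
Since $Y_1(1)>x_1$, it follows that $x\in\mathcal X$. In the same way, given $x$ and $Y_1(A)$, the entry $Y_1(1)$ is dominated by the minimum of $A-1$ independent uniform points of $(x_1,Y_1(A))$. This forces $Y_1(A)\to\infty$ almost surely.

Hence $\lambda_k(L)=\#\{\alpha:Y_k(\alpha)<L\}$ is a finite shape. Let $\mathcal G_L$ be generated by $x$ and by all the variables $Y_k(\alpha)\vee L$. These $\sigma$-fields decrease in $L$. Given $\mathcal G_L$, the entries below $L$ have law $\UU_{x,\lambda(L),L}$. Along integers $L$, this law therefore converges almost surely to the conditional law of $Y$ given $\mathcal G_\infty=\bigcap_L\mathcal G_L$.

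Let $c_k=\limsup\lambda_k(L)/L$, which is $\mathcal G_\infty$-measurable. If $c_1=\infty$, the comparison with uniform points gives $Y_1(1)=x_1$. So $c\in\mathcal C$. When $c_k>0$, apply Lemma~\ref{lem:speed} along a subsequence realizing the upper limit. It gives $\liminf\lambda_k(L)/L\ge c_k$ almost surely. Thus $\lambda_k(L)/L\to c_k$, or equivalently $\alpha/Y_k(\alpha)\to c_k$.

Given $\mathcal G_L$ and $Y(0),\dots,Y(\alpha)$, the later entries below $L$ form a uniform array started from $Y(\alpha)$, whose shape consists of the positive parts among the $\lambda_k(L)-\alpha$. By Lemma~\ref{lem:onestep}, the conditional law of $Y(\alpha+1)$ converges to $\Pi_c(Y(\alpha),\cdot)$. Since $c$ is measurable with respect to every $\mathcal G_L$, the law of $Y$ given $(x,c)$ is $\QQ_{x,c}$.

Conversely, fix $(x,c)\in\mathcal X\times\mathcal C$ and take the shapes \eqref{choice}. Since $Y_k(\alpha)\le x_{k+\alpha}$, the laws $\UU_{x,\lambda,L}$ have a subsequential limit $Y$. It satisfies \eqref{interlace} with weak inequalities. By Lemma~\ref{lem:onestep}, $Y(1)$ has law $\Pi_c(x,\cdot)$, so it interlaces strictly with $x$.

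We show that all the inequalities are strict. Given the others, an entry with $\alpha\ge1$ is uniform on the interval between its lower and upper neighbours, which may be a single point. This property is preserved under weak limits. So if such an entry equals one of its neighbours, then almost surely the interval is a point, and the entry equals a lower neighbour. Passing to a lower neighbour decreases $2k+\alpha$ by one. Iterating, we reach a tie $Y_k(1)=Y_k(0)$, which is impossible.

The uniform law on finitely many entries is continuous in the boundary data wherever the volume is positive. Hence $Y$ is Gibbsian. Let $c'$ be its random sequence of rates. Lemma~\ref{lem:speed} gives $c'\ge c$, and the first part of the theorem gives $\Pi_c(x,\cdot)=\E\,\Pi_{c'}(x,\cdot)$. By the last assertion of Lemma~\ref{lem:onestep}, $c'=c$ almost surely. So $Y$ has law $\QQ_{x,c}$ and rates $c$. \qed

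\begin{proof}[Proof of Corollary~\ref{cor:main} (iv)]
The hypothesis gives $c\equiv0$, so it suffices to show that $\cB(\cdot,t)$ also has zero rates. By \cite[Theorem 1.3]{BHW}, it is Gibbsian and $\cB(\alpha,t)$ has intensity $\int_0^{1/4}J_\alpha(2\sqrt{xu})^2du$. This is at most $(x/4)^\alpha/(\alpha!)^2$. Hence $\bP(\cB_1(\alpha,t)\le M\alpha)\to0$ for every $M$.
\end{proof}

\appendix
\section{Bessel Function}\label{sec:A}
We prove Lemma~\ref{lem:kernel}. Weber's integral reads
\begin{equation}\label{weber}
\int_0^\infty e^{-tu}g(ux)g(uy)u^\alpha du=t^{-\alpha-1}e^{-(x+y)/t}g(-xy/t^2),\qquad t>0,\ x,y\in\mathbb C.
\end{equation}
It implies $\int p_t(x,y)g(uy)\,dy=e^{-tu}g(ux)$ for all $u\in\mathbb C$. Applying it twice and differentiating in $t$ gives the Hankel inversion formula
\begin{equation}\label{hankel}
\int_0^\infty x^\alpha g(vx)\int_0^\infty u^\alpha g(ux)F(u)\,du\,dx=F(v),\qquad v\in\mathbb C,
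\end{equation}
whenever $F(u)$ is $e^{-tu}$ times a polynomial.

For elementary $\theta$, the function $\Phi(u)$ is a constant multiple of $e^{-Tu}\prod_j(u+a_j)$. Put
\[
\phi_j(s,x)=\int_0^\infty\frac{\Phi(u)e^{su}g(ux)}{\Phi'(-a_j)(u+a_j)}\,u^\alpha du,\qquad\psi_j(t,y)=y^\alpha e^{ta_j}g(-a_jy).
\]
By \eqref{weber}, the $\phi_j(s,\cdot)$ span the polynomials of degree less than $N$ multiplied by $e^{-x/(T-s)}$. Substituting in \eqref{def:p}, we find that the joint density of $X^\theta$ at times $t_1<\dots<t_m<T$ is proportional to
\[
\det[\psi_j(t_1,x_i^{(1)})]\;\prod_{l<m}\det[p_{t_{l+1}-t_l}(x_i^{(l)},x_j^{(l+1)})]\;\det[\phi_j(t_m,x_i^{(m)})].
\]
The eigenfunction relation above and the symmetry of $x^\alpha p_t(x,y)$ give
\[
\int p_{t-s}(x,y)\phi_j(t,y)\,dy=\phi_j(s,x),\qquad\int\psi_j(s,x)p_{t-s}(x,y)\,dx=\psi_j(t,y).
\]
Also, \eqref{hankel} at $v=-a_j$ gives $\int\phi_i(s,x)\psi_j(s,x)\,dx=\delta_{ij}$. By the Eynard--Mehta theorem \cite{EM}, $X^\theta$ is determinantal with kernel
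\[
-\mathbf 1_{s<t}\,p_{t-s}(x,y)+\sum_j\phi_j(s,x)\psi_j(t,y).
\]
Now close $\Gamma_\mu$ to the left in \eqref{def:K}, which is allowed because $t<T$. The residues at $v=-a_j$ produce the sum above. The residue at $v=u$, present when $u<\mu$, cancels the integral term of $K_\mu$. \qed

\end{document}
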